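# Maximal entropy, periodic measures and large deviations for the Bunimovich stadium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the billiard map of every Bunimovich stadium has a unique measure of maximal entropy, and that its periodic measures are dense among its ergodic measures. After the bouncing ball families and the two glancing limits are collapsed to points, the map has periodic specification and satisfies the level-2 large deviation principle for this measure.

## 1. Introduction

Let $Q$ be the convex hull of two closed unit discs whose centres lie on a horizontal line at distance $\ell>0$. Its boundary consists of four open *sides*, two segments and two semicircles, which meet at four *junctions*. A collision of the billiard in $Q$ is recorded by its arclength position $s$ and the angle $\varphi$ between the outgoing velocity and the inward normal. The *stadium map* $T$ sends each collision to the next. It is a homeomorphism of
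$$M=\partial Q\times(-\pi/2,\pi/2),$$
and it is mixing for the measure $\cos\varphi\,ds\,d\varphi$ ([Bu]; see also [CM, Ch. 8] and [Mar]). Let $h$ be the supremum of the entropies $h(\nu)$ of the $T$-invariant probability measures on $M$.

Hyperbolicity degenerates in two places. The vertical orbits of period two fill two closed segments in $M$, whose union we call $P$. Near the ends $\varphi=\pm\pi/2$, orbits slide along the boundary. Let $\overline M$ be obtained from $M$ by adding a point at each end and collapsing each segment of $P$ to a point. Then $\overline M$ is a sphere, consisting of $M\setminus P$ and four points, and $T$ induces a topologically mixing homeomorphism $\overline T$ of it.

Write $\mathcal E_n(x)=\frac1n\sum_{j<n}\delta_{\overline T^jx}$. The *level-2 large deviation principle* holds with reference measure $\mu$ and lower semicontinuous rate function $\mathcal J$ if
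$$\limsup_{n\to\infty}\frac1n\log\mu\{\mathcal E_n\in\mathcal K\}\le-\inf_{\mathcal K}\mathcal J,\qquad
\liminf_{n\to\infty}\frac1n\log\mu\{\mathcal E_n\in\mathcal U\}\ge-\inf_{\mathcal U}\mathcal J$$
for all weak\* closed sets $\mathcal K$ and open sets $\mathcal U$ of probability measures on $\overline M$.

The closest earlier work concerns three families.

- **Piecewise monotonic interval maps.** Hofbauer [H] proved uniqueness of the measure of maximal entropy for transitive maps of positive entropy. Chung and Yamamoto [CY] derived large deviations from density of periodic measures. Shinoda and Yamamoto [SY], extending Hofbauer and Raith [HR], obtained both properties for all transitive generalized $(\alpha,\beta)$-transformations.
- **Finite horizon Sinai billiards.** Baladi and Demers [BD] proved uniqueness for the billiard map under a sparse recurrence condition. Climenhaga and Day [CD] removed that condition. In [CD, §1.5] they name the stadium as a setting they hope can eventually be reached.
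- **The stadium.** A generating partition was found in [BC], and bounds on the entropy in [MZ, CT]. To our knowledge, uniqueness of the measure of maximal entropy and density of periodic measures were not known for any $\ell$.

The stadium map is piecewise monotonic for a partial order on the plane (§2.1). We show that the conclusions of [SY] have counterparts for it, although it is two-dimensional and not uniformly hyperbolic.

**Theorem A.** *For every $\ell>0$, the stadium map has exactly one measure of maximal entropy $\mu$. This measure has full support and the Kolmogorov property. Moreover, $(\overline M,\overline T)$ satisfies the level-2 large deviation principle with reference measure $\mu$, where $\mathcal J(\nu)=h-h(\nu)$ for invariant $\nu$ and $\mathcal J(\nu)=\infty$ otherwise.*

The main step is to recover specification on $\overline M$. A homeomorphism $f$ has *specification* if for every $\varepsilon>0$ there is $N$ with the following property. Given points $x_i$ and integers $s_1\le t_1<\dots<s_m\le t_m$ with $s_{i+1}-t_i\ge N$, some $y$ satisfies $d(f^jy,f^jx_i)\le\varepsilon$ for $s_i\le j\le t_i$ and all $i$. It has *periodic specification* if one can also require $f^py=y$, for any given $p\ge t_m-s_1+N$.

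Following Kato [K], $f$ is *continuum-wise expansive* if there is $\varepsilon_*>0$ such that every continuum $C$ with $\sup_{n\in\mathbb Z}\operatorname{diam}f^nC\le\varepsilon_*$ is a point. Blokh [Bl] proved specification for mixing continuous interval maps. We use a counterpart on surfaces.

**Proposition A.** *A topologically mixing, continuum-wise expansive homeomorphism of a closed surface has specification. If it is a $C^1$ diffeomorphism near some periodic saddle orbit, it has periodic specification.*

**Theorem B.** *For every $\ell>0$, the map $\overline T$ is continuum-wise expansive and has periodic specification. The periodic measures of $T$ are dense in its ergodic measures on $M$.*

Several ideas come from earlier work. The monotonicity in §2.1 is the cone structure of Bunimovich and Wojtkowski [Bu, W], and the partition is of the kind used in [BC]. Lemma 3.1 follows Kato. Planar topology was used to connect hyperbolic sets in [BCS]. The fixed point argument in §3.1 is due to Papini and Zanolin [PZ]. Counting words by their last long prefix follows [BD, CD], and §3.3 also draws on Bowen [Bo] and Ledrappier [L].

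Section 2 develops the geometry and the coding. Section 3 proves Proposition A, Theorem B and Theorem A, in that order.

## 2. Preliminaries

The letter $K$ denotes positive constants that may change from line to line. A *continuum* is a nonempty compact connected metric space. We use three standard facts (see [N, Ch. V] for the first two).

**(C1)** If no component of a compact metric space meets both of two closed subsets, then the space splits into two disjoint closed sets, one containing each. In particular, a continuous real function on a continuum maps some subcontinuum onto any given closed interval in its range.

**(C2)** Every nonempty open subset of a nontrivial continuum contains a nontrivial continuum.

**(C3)** If a compact subset of a topological rectangle meets every arc joining two opposite sides, then it contains a continuum joining the other two sides.

### 2.1. Piecewise monotonicity

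Put $\xi=s$ on the segments and $\xi=-s$ on the semicircles. Let $c$ and $c_1$ be the values of $\cos\varphi$ at $x$ and $Tx$, and let $\tau$ be the length of the chord between them. By [CM, (2.26)], the matrix $c_1DT$ in the coordinates $(\xi,\varphi)$ is the following, up to a sign depending only on the case:

$$
\begin{array}{c|cc}
 & \text{to a segment}&\text{to a semicircle}\\ \hline
\text{from a segment}&\begin{pmatrix}c&\tau\\0&c_1\end{pmatrix}&\begin{pmatrix}c&\tau\\c&\tau-c_1\end{pmatrix}\\[3mm]
\text{from a semicircle}&\begin{pmatrix}\tau-c&\tau\\c_1&c_1\end{pmatrix}&\begin{pmatrix}\tau-c&\tau\\ \tau-c-c_1&\tau-c_1\end{pmatrix}
\end{array}
\tag{2.1}
$$

Both discs lie in $Q$. Hence $\tau\ge2c$ if $x$ is on a semicircle, and $\tau\ge2c_1$ if $Tx$ is. All entries are therefore nonnegative.

A *piece* is a component of the set of $x$ such that neither $x$ nor $Tx$ is at a junction. Over each side, the points sent to a given junction form a decreasing graph, by the first rows of (2.1). So each piece is a band between decreasing graphs or the lines $\varphi=\pm\pi/2$. There are 16 pieces.

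Call a curve *increasing* if $\xi$ and $\varphi$ are both nondecreasing, or both nonincreasing, along it. By (2.1), $T$ maps an increasing curve in a piece to an increasing curve. It does not decrease the *$p$-length* $\int\cos\varphi\,|d\xi|$ of such a curve.

For a word $w=w_0\cdots w_{n-1}$ in the pieces, define the open *cell* $Z(w)=\bigcap_{j<n}T^{-j}w_j$. Let $\mathcal L_n$ be the set of words of length $n$ with nonempty cell. A point is *regular* if its orbit never hits a junction. Regular points are dense.

Two points over the same side are *u-comparable* if $\Delta\xi\,\Delta\varphi\ge0$, and *s-comparable* if $\Delta\xi\,\Delta\varphi\le0$. A set is *u-convex* if it contains the coordinate rectangle spanned by any two u-comparable points in it. We define *s-convex* in the same way. Time reversal $(s,\varphi)\mapsto(s,-\varphi)$ conjugates $T$ to $T^{-1}$ and exchanges these notions.

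**Lemma 2.1.** *For $w\in\mathcal L_n$, the cell $Z(w)$ is connected and u-convex, and $T^nZ(w)$ is s-convex.*

*Proof.* Pieces are u-convex. By induction on time, an increasing curve with both ends in $Z(w)$ has increasing images lying in $w_0,\dots,w_{n-1}$. Thus $Z(w)$ is u-convex. Time reversal gives the last assertion.

Connectedness follows by induction if $A\cap B$ is connected whenever $A$ and $B$ are open and connected, $A$ is s-convex and $B$ is u-convex. Take $x,y\in A\cap B$. By symmetry, assume they are u-comparable, and let $R\subset B$ be their rectangle.

Apply the nearest point projection onto $R$ to a path in $A$ from $x$ to $y$. A point $z\in A\setminus R$ projects to $x$, to $y$, or into the rectangle spanned by $z$ and one of $x,y$ that is s-comparable with $z$. So the projected path lies in $A\cap R\subset A\cap B$. ∎

**Lemma 2.2.** *Suppose exactly $J$ of the collisions $x,Tx,\dots,T^nx$ are at junctions. Then the nearby points for which one of these collisions is at a junction cut a small disc about $x$ into at most $\max\{1,2J\}$ sectors.*

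*Proof.* In terms of position and velocity, $T$ is a semialgebraic homeomorphism. The set in question is thus a union of $J$ semialgebraic arcs through $x$, with at most $2J$ half-branches in all. Apply the local conic structure of semialgebraic sets [BCR, §9.3]. ∎

### 2.2. Passages and visits

An orbit outside $P$ alternates between *passages* through the central rectangle and *visits* to the half-discs. We call both of these *stages*. Consecutive stages are separated by a *crossing* of one of the two vertical diameters.

Let $\Sigma$ be the surface of crossings. Its points are the nonvertical unit vectors on these diameters. At a junction, reflected vectors are identified and horizontal vectors are omitted. The horizontal velocity at a crossing is nonzero, so crossings depend continuously on the orbit, and the map $F$ to the next crossing is a homeomorphism of $\Sigma$. We give $\Sigma$ a metric invariant under time reversal.

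The *label* of a regular stage is its number $k$ of collisions, together with a sign when needed. The sign records the first segment hit in a passage with $k\ge1$, and the sense of rotation in a visit with $k\ge2$. Given the initial component of $\Sigma$, the labels of consecutive stages determine the pieces of all their collisions except the last.

We attach to each stage a *depth* $D$, a continuous function of its initial crossing. When $D>2$ we also attach continuous *phases* $a,b\in\mathbb R/\mathbb Z$.

- For a passage making angle $\theta$ with the vertical, put $D=\ell/(2\tan\theta)$. Let $y_0,y_1\in[-1,1]$ be its initial and final heights, each measured in the current direction of vertical motion. Put $a=(1-y_0)/2$ and $b=(1+y_1)/2$.
- In a visit, the angle $\gamma=\pi/2-|\varphi|$ is constant, and consecutive collisions are $2\gamma$ apart. Put $D=\pi/(2\gamma)$. Let $2\gamma a$ be the arclength from the entrance junction to the first collision, and $2\gamma b$ that from the last collision to the exit junction.

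In both cases
$$|k-D|\le1,\qquad a+b\equiv D\pmod 1,\tag{2.2}$$
and time reversal exchanges $a$ and $b$. The set
$$\Sigma_N=\{z:D(z)\le N,\ D(F^{-1}z)\le N\}$$
is compact, since one inequality keeps $z$ away from vertical vectors and the other away from the omitted ones.

Put $\kappa=\sqrt{1+\ell^2}-1$, the distance from either disc to the opposite semicircle. Put $g(k)=\max\{1+\kappa,\ k\min(1,\kappa/\pi)\}$.

**Lemma 2.3.** *Let $x,y$ be regular points on the same semicircle, with $\cos\varphi\ge c_0>0$, occupying the same position in their visits. Number these visits $0$. Suppose the stages $-n_-,\dots,n_+$ of the two orbits have the same labels, with $k_i$ collisions in stage $i$, where $n_\pm\ge4$. Then*
$$|x-y|\le\frac{\pi}{c_0}\max\{\Pi_+^{-1},\Pi_-^{-1}\},\qquad \Pi_\pm=\prod_{i=2}^{n_\pm-2}g(k_{\pm i})^{1/2}.$$

*Proof.* By time reversal, assume $x$ and $y$ are u-comparable. By Lemma 2.1, the segment joining them follows the same pieces, and its images are increasing. After one step its $p$-length is at least $c_0|x-y|$.

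Let stage $i$ be a passage. Multiply the matrices (2.1) from the last collision of visit $i-1$ to the first collision of visit $i+1$. This shows that the $p$-length grows pointwise by a factor of at least $1+(\tau-2c)/c$, where $\tau$ is now the total distance travelled.

The first $2c$ of this distance is a chord of the disc. Hence $\tau-2c\ge\max\{\kappa,2(k_i-1)\}$. Also $c\le\pi/(2(k_{i-1}-1))$ when $k_{i-1}\ge2$. The factor is therefore at least $\max\{g(k_{i-1}),g(k_i)\}$.

Multiply over odd $i$ with $3\le i<n_+$. An increasing curve over a semicircle has $p$-length at most $\pi$, and the bound follows. ∎

The next lemma describes how an orbit leaves the degenerate regions. The factor 3 for long passages is familiar from [Mar].

**Lemma 2.4.** *There is an integer $N_0\ge16$ with the following property. Suppose a stage has $D\ge N_0$ and $b\in[0,\frac12]$. Let $D'$ and $a'$ belong to the next stage of the same kind. Then $a'\in[\frac12,1]$. Moreover, $D'=D$ if $b=\frac12$, and $D'\le D/3$ if $b=0$.*

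*Proof.* Consider a passage. By symmetry, the particle enters the half-disc moving upwards at height $-(1-2b)$. Its line has distance $\sin\chi=(1-2b)\sin\theta$ from the centre. It hits the semicircle at angle $\theta+\chi$ from the top, and leaves downwards at angle $\theta'=\theta+2\chi$ with the vertical.

It then meets the diameter at height $\sin\chi/\sin\theta'\in[0,1)$, before any further collision. Hence $a'\in[\frac12,1]$. Also $\theta'=\theta$ at $b=\frac12$, and $\theta'=3\theta$ at $b=0$.

Now consider a visit. The last chord is inclined away from the nearby segment by the angle $\alpha=\gamma(1-2b)\in[0,\gamma]$. Its distance from the other centre is
$$\cos\gamma'=\cos\gamma-\ell\sin\alpha .$$
It hits the other semicircle at arclength $\alpha+\gamma'$ from the junction. Thus $a'=(\alpha+\gamma')/(2\gamma')\in[\frac12,1]$. At $b=\frac12$ we have $\gamma'=\gamma$. At $b=0$ we have $\gamma'\sim\sqrt{2\ell\gamma}$, which exceeds $3\gamma$ for small $\gamma$. ∎

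### 2.3. Symbolic dynamics

Let $(X,\sigma)$ be the two-sided subshift with language $\bigcup_n\mathcal L_n$. From now on, distances and closures in $\overline M$ refer to a fixed round metric.

**Lemma 2.5.**

1. *A point of $\overline M$ lies in the closure of $Z(w)$ for at most $Kn$ words $w\in\mathcal L_n$.*
2. *The diameters in $\overline M$ of the sets $\bigcap_{|j|\le n}T^{-j}\omega_j$ tend to zero uniformly in $\omega\in X$. Their closures define a factor map $\pi\colon X\to\overline M$.*
3. *The map $\pi$ preserves the entropy of every invariant measure. The entropy function of $\overline T$ is upper semicontinuous, and $h=h_{\rm top}(\overline T)=h_{\rm top}(\sigma)$.*

*Proof.* (1) For points of $M\setminus P$, use Lemma 2.2. For a segment of $P$, use it at the two endpoints; the interior points contribute one word.

Near an end of $M$, the first $n+1$ collisions are as glancing as we wish. By (2.2), each visit they meet has more than $n$ collisions, and each passage has at most one. So the word involves at most one change of half-disc, which leaves at most $Kn$ possibilities.

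(2) By compactness it suffices to treat a fixed $\omega$, and we may shift it. If $\omega$ has infinitely many stages in both directions, apply Lemma 2.3 at a collision in a visit. The length of that visit bounds $\cos\varphi$ from below.

Otherwise $\omega$ begins or ends with an infinite stage. The depth then tends to infinity, and the sets shrink to one of the four special points. The map $\pi$ is onto because regular points are dense.

(3) By (1), the fibres of $\pi$ have zero topological entropy. The Ledrappier–Walters formula [LW] bounds the loss of entropy under a factor map by the entropy of its fibres, so there is no loss. Invariant measures lift to $X$, where entropy is upper semicontinuous. Finally, the ergodic measures of $T$ and $\overline T$ with positive entropy are all carried by $M\setminus P$, where the two maps agree. ∎

## 3. Proofs

### 3.1. Proof of Proposition A

Fix a Riemannian metric on the surface, and take $\varepsilon_*$ small compared with its diameter and injectivity radius. A continuum $C$ is *$k$-stable* if $\operatorname{diam}f^jC\le\varepsilon_*$ for $0\le j\le k$. It is *$k$-unstable* if the same holds for $-k\le j\le0$.

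The space of continua is compact in the Hausdorff metric. So for every $\varepsilon>0$ there is $k(\varepsilon)$ such that
$$C\text{ is }k(\varepsilon)\text{-stable and }k(\varepsilon)\text{-unstable}\ \Longrightarrow\ \operatorname{diam}C<\varepsilon.\tag{3.1}$$
Choose $\delta(\varepsilon)\le\varepsilon$ so that $d(x,y)<\delta(\varepsilon)$ implies $d(f^jx,f^jy)<\varepsilon$ for $|j|\le k(\varepsilon)$. Note also that mixing is uniform over balls of a fixed radius.

**Lemma 3.1.** *Let $0<\varepsilon\le\varepsilon_*$.*

1. *Let $\delta>0$ and $n\ge k\ge\max\{k(\delta),k(\varepsilon)\}$. Let $C$ be a $k$-unstable arc of diameter at least $\delta$, and let $x\in C$. Then some subarc $C'\ni x$ has $\operatorname{diam}f^jC'\le\varepsilon$ for $0\le j\le n$, and $\operatorname{diam}f^nC'\ge\delta(\varepsilon)$.*
2. *For every $x$ and $n$ there is an arc $E\ni x$ with $\operatorname{diam}E\ge\delta(\varepsilon)$ and $\operatorname{diam}f^jE\le\varepsilon$ for $0\le j\le n$.*

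*Proof.* (1) By (3.1), $C$ is not $n$-stable. By continuity, some subarc $C'\ni x$ has $\max_{0\le j\le n}\operatorname{diam}f^jC'=\varepsilon$. Let $j$ attain the maximum. The arc $f^jC'$ is $k(\varepsilon)$-unstable, so (3.1) forces $n-j<k(\varepsilon)$. Hence $\operatorname{diam}f^nC'\ge\delta(\varepsilon)$.

(2) Let $N\ge n$ be large. By mixing, the ball $B(f^Nx,\delta(\varepsilon)/2)$ has a radius whose image under $f^{-N}$ has diameter greater than $\varepsilon$. Choose an initial subarc $C'$ of this radius with $\max_{0\le j\le N}\operatorname{diam}f^{-j}C'=\varepsilon$.

The maximum is attained at some $j>k(\varepsilon)$, by the choice of $\delta(\varepsilon)$. Then (3.1) forces $N-j<k(\varepsilon)$, and $E=f^{-N}C'$ works. ∎

**Lemma 3.2.** *For every $\delta>0$ there is $k$ with the following property. If $C$ is a $k$-unstable arc and $E$ is a $k$-stable arc, both of diameter at least $\delta$, then $f^nC\cap E\ne\emptyset$ for all $n\ge k$.*

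*Proof.* Put $\delta_0=\delta(\varepsilon_*)$. There are $\rho\in(0,\delta_0/20)$ and $k_1\ge\max\{k(\delta_0),k(\varepsilon_*)\}$ such that:

$(\ast)$ no $k_1$-stable arc of diameter at least $\delta_0/20$ lies in the $\rho$-neighbourhood of the union of two $k_1$-unstable arcs.

Otherwise, Hausdorff limits give a nontrivial continuum that is $k$-stable for all $k$, inside the union of two continua that are $k$-unstable for all $k$. By (C2), it has a nontrivial subcontinuum inside one of the two. This contradicts continuum-wise expansiveness.

*Step 1: many disjoint arcs.* Let $m$ be large in terms of $\delta_0$ and $\rho$. Using concentric annuli, choose $m$ subarcs of $C$ whose diameters and mutual distances are at least $\delta/(4m)$.

If $k$ is large, Lemma 3.1(1) gives $k_1$-unstable arcs $A_1,\dots,A_m\subset f^{n_1}C$ of diameter at least $\delta_0$. Their mutual distances are at least $2r$, where $0<r<\delta_0/100$. Neither $n_1$ nor $r$ depends on $C$.

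*Step 2: a trap.* Many of the $A_i$ meet a single ball $B(z,\delta_0/100)$. Each of these contains a crosscut joining the two boundary circles of the annulus
$$\delta_0/100\le d(z,\cdot)\le\delta_0/3.$$
The crosscuts divide the annulus into as many Jordan domains. As $m$ is large, one such domain $G$ has too little area to contain a ball of radius $\rho$.

By (C3), the circle of radius $\delta_0/6$ about $z$ joins the two crosscuts bounding $G$ within $\overline G$. It therefore contains the centre $y$ of a ball $U=B(y,r)\subset G$.

We claim that every $k_1$-stable arc of diameter at least $\delta_0$ that meets $U$ also meets some $A_i$. If not, it has a subarc of diameter at least $\delta_0/20$ in $G\cap\overline B(y,\delta_0/10)$. Each point of this subarc is within $\rho$ of $\partial G$, but farther than $\rho$ from the boundary circles. This contradicts $(\ast)$.

The same construction for $f^{-1}$ gives a ball $U'=B(y',r)$, after adjusting $n_1$ and $r$ to serve in both cases. Every $k_1$-unstable arc of diameter at least $\delta_0$ that meets $U'$ also meets $f^{-n_1}E$.

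*Step 3: joining the traps.* Let $n$ be large, independently of $C$ and $E$. By mixing there is $x\in U$ with $f^nx\in B(y',r/2)$. Lemma 3.1(2) gives a $2n$-stable arc through $x$ of diameter at least $\delta_0$. This arc meets some $A_i$ at a point $x'$.

By (3.1), the $n$th image of that arc has diameter less than $r/2$. Hence $f^nx'\in U'$. By Lemma 3.1(1), $f^nA_i$ contains a $k_1$-unstable arc through $f^nx'$ of diameter at least $\delta_0$. This arc meets $f^{-n_1}E$. Thus $f^{n+2n_1}C$ meets $E$. ∎

**Lemma 3.3.** *Let $\varepsilon\le\varepsilon_*$ and $0<\delta\le\delta(\varepsilon)$, and let $k$ be sufficiently large. Let $C$ be a $k$-unstable arc of diameter at least $\delta$. For any point $x$, any $n\ge0$ and any $s\ge k$, there is a subarc $C'$ such that*
$$d(f^{s+j}y,f^jx)\le2\varepsilon\qquad(y\in C',\ 0\le j\le n),$$
*and $f^{s+n}C'$ is again a $k$-unstable arc of diameter at least $\delta$.*

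*Proof.* Take $E\ni x$ from Lemma 3.1(2), with $\max\{n,k\}$ in place of $n$. By Lemma 3.2, some $y_0\in C$ has $f^sy_0\in E$. Apply Lemma 3.1(1) at $y_0$ for time $s+n$. ∎

To prove specification, start with an arc given by Lemma 3.1(2) for $f^{-1}$, and apply Lemma 3.3 once for each orbit segment.

Now suppose there is a saddle orbit of period $q$. Hartman–Grobman coordinates give $\delta_1>0$ and, for every $k$, a rectangle $R$ with three properties:

- $R$ is $qk$-stable;
- its top and bottom are at least $\delta_1$ apart;
- the $f^{qk}$-images of its left and right sides are at least $\delta_1$ apart.

Take $\delta=\min\{\delta_1,\delta(\varepsilon)\}$ and $k$ large. Call an arc in $R$ *horizontal* if it joins the left and right sides.

The $f^{qk}$-image of a horizontal arc is $k$-unstable and has diameter at least $\delta$. Apply Lemma 3.3 to it for each prescribed segment. After any further time $n\ge k$, the resulting arc meets every arc joining the top and bottom of $R$, by Lemma 3.2. By (C3), it contains a horizontal subarc.

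Fix a total time $p$ that leaves at least $(q+2)k$ steps beyond the prescribed window. Let $Y$ be the compact set of $y\in R$ that perform the prescribed shadowing, starting at time $(q+1)k$, and satisfy $f^py\in R$. We have shown that every horizontal arc has a subarc in $Y$ whose $f^p$-image is horizontal.

Consequently, the set of $y\in Y$ for which $y$ and $f^py$ have the same first coordinate meets every horizontal arc. By (C3), it contains a continuum joining the top and bottom of $R$. On this continuum the second coordinates agree at some point. That point is fixed by $f^p$. ∎

### 3.2. Proof of Theorem B

The following proposition is the central geometric fact.

**Proposition 3.4.** *There are $N$ and $\rho>0$ with the following property. Let $\Gamma\subset\Sigma$ be a continuum, and put $\Gamma_i=F^i\Gamma$. If every $\Gamma_i$ that meets $\Sigma_N$ has diameter less than $\rho$, then $\Gamma$ is a point.*

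*Proof.* A *strand of depth $D_0$* is a continuum in $\Sigma$ on which $D\in[D_0,D_0+4]$ and the range of $b$ is exactly $[0,\frac12]$.

*Step 1: strands descend.* Let $E$ be a strand of depth $D_0\ge N_0$. By Lemma 2.4, the depth on $F^2E$ takes a value at least $D_0$ and a value at most $(D_0+4)/3\le D_0/2$. By (C1), its range on some subcontinuum is exactly $[D_0/2,D_0/2+4]$.

There $a\in[\frac12,1]$, so $D-a$ is a continuous real lift of $b$ whose range has length at least $3$. Applying (C1) again, we find a strand of depth $D_0/2$ in $F^2E$.

By repetition, some image of $E$ contains a strand with depth in $[N_0/2,N_0)$. All such strands lie in a fixed compact set on which $b$ is continuous. So they lie in some $\Sigma_{N_1}$ and have diameter at least some $\rho_0>0$.

We require $N\ge N_1$ and $\rho\le\rho_0$. Then no $\Gamma_i$ contains a strand of depth at least $N_0$. By time reversal, the same holds with $a$ in place of $b$.

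*Step 2: each stage has boundedly many labels.* Suppose $D$ maps a subcontinuum $E$ of $\Gamma_i$ onto $[D_0,D_0+4]$, where $D_0\ge N_0$. By Step 1 and (C1), the set $E\cap b^{-1}[0,\frac12]$ splits into two closed parts, containing the points with $b=0$ and $b=\frac12$ respectively.

Add $1$ to $b$ on the first part, and use values in $[\frac12,1]$ on $b^{-1}[\frac12,1]$. This gives a continuous lift of $b$ to $[0,\frac32]$. The same is true of $a$. By (2.2), $D$ oscillates by at most $3$ on $E$, a contradiction.

Thus $D(\Gamma_i)$ has length at most $N_0+4$. Say that a sequence of labels is *present* if regular crossings with these labels accumulate on $\Gamma$. By (2.2), at most
$$B=2(N_0+7)$$
labels are present at any one stage. This bound does not depend on $N$.

*Step 3: counting.* Choose $m$, and then $N\ge N_1$, so that
$$(2m+6)^{1/m}\le(1+\kappa)^{1/8},\qquad \Theta:=\frac{g(N-1)}{1+\kappa}\ge B^{16}.$$

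Every collision at a junction is a crossing. Apply Lemma 2.2 from the collision before a given crossing to the collision after the $m$th subsequent crossing. It shows that each point of $\Sigma$ has a neighbourhood carrying at most $2m+6$ label sequences for the next $m$ stages. Choose $\rho\le\rho_0$ so that every set of diameter less than $\rho$ meeting $\Sigma_N$ lies in such a neighbourhood.

Call $i$ *high* if $\Gamma_i\cap\Sigma_N=\emptyset$. Let $H(n)$ be the number of high indices in $[0,n]$, and put
$$\Lambda_+(n)=(1+\kappa)^{n/2}\,\Theta^{H(n)/4}.$$
Read the stages $0,\dots,n$ in order, taking one stage at a high index and a block of $m$ stages at any other index. The number of present sequences is then at most
$$(2m+6)^{n/m+1}B^{H(n)}\le K\Lambda_+(n)^{1/4}.$$

At a high index $i$, every present sequence has $k_{i-1}\ge N-1$ or $k_i\ge N-1$. So at least $H(n)/2-3$ indices $j\in[2,n-2]$ have $k_j\ge N-1$. The product in Lemma 2.3 therefore satisfies $\Pi_+\ge K^{-1}\Lambda_+(n)$. Define $\Lambda_-$ in the same way for the past.

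We may assume that stage $0$ is a visit. Given a large $L$, choose $n_\pm$ with $L\le\Lambda_\pm(n_\pm)\le KL$. This is possible because the successive ratios of $\Lambda_\pm$ are bounded. At most $KL^{1/2}$ sequences are present on the stages $-n_-,\dots,n_+$.

Near $\Gamma$, the value of $\cos\varphi$ in visit $0$ is bounded below, and a regular crossing is a Lipschitz function of the first collision of that visit. Lemma 2.3 thus covers $\Gamma$ by $KL^{1/2}$ closed sets of diameter at most $K/L$. Since $\Gamma$ is connected, $\operatorname{diam}\Gamma\le KL^{-1/2}$. Let $L\to\infty$. ∎

We now transfer this to $\overline T$. Each $z\in\Sigma_N$ has a neighbourhood of diameter less than $\rho$ that corresponds homeomorphically, along orbits, to an open set of collisions in $M\setminus P$. By compactness we may use finitely many such correspondences, with a uniform margin $\varepsilon_*>0$ in $\overline M$.

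Suppose a nontrivial continuum $C\subset\overline M$ has $\operatorname{diam}\overline T^nC\le\varepsilon_*$ for all $n$. By (C2), we may assume that $C\subset M\setminus P$ and that $C$ corresponds homeomorphically to a continuum $\Gamma\subset\Sigma$.

If $\Gamma_i$ meets $\Sigma_N$, then some $T^nC$ lies in the domain of one of the chosen correspondences, whose value at one point is the relevant point of $\Gamma_i$. Two continuous choices of a crossing along the orbits of a connected set agree everywhere if they agree once. Hence $\operatorname{diam}\Gamma_i<\rho$. This contradicts Proposition 3.4, so $\overline T$ is continuum-wise expansive.

Along the horizontal orbit of period two, (2.1) gives
$$DT=\begin{pmatrix}\ell+1&\ell+2\\ \ell&\ell+1\end{pmatrix}.$$
This orbit is a saddle, and Proposition A gives periodic specification.

Periodic specification implies that periodic measures are dense in all invariant measures [S]. Let $\nu$ be ergodic for $T$. If $\nu(P)=1$, then $\nu$ is itself periodic. Otherwise $\nu$ is carried by the open subset $M\setminus P$ of $\overline M$. Periodic measures converging to $\nu$ on $\overline M$ are eventually carried by that subset, and they converge there as well. ∎

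### 3.3. Proof of Theorem A

Specification gives $h>0$. Using Lemma 2.5(1), choose $m$ and $\delta>0$ so that any subset of $\overline M$ of diameter less than $\delta$ meets at most $e^{hm/2}$ of the sets $Z(w)$ with $w\in\mathcal L_m$, and at most $e^{hm/2}$ of the sets $T^mZ(w)$.

A word $w$ is *right-long* if $\operatorname{diam}T^{|w|}Z(w)\ge\delta$, and *left-long* if $\operatorname{diam}Z(w)\ge\delta$. The empty word counts as both.

**Lemma 3.5.** *For every $\varepsilon>0$ there is $k$ with the following property. Let $v$ be right-long and $w$ left-long, both of length at least $k$. For all $x\in\overline M$, $n\ge0$ and $s,t\ge k$, there is a regular $y\in Z(v)$ with*
$$T^{|v|+s+n+t}y\in Z(w),\qquad d(\overline T^{|v|+s+j}y,\overline T^jx)<\varepsilon\quad(0\le j\le n).$$

*Proof.* By Lemma 2.1, $T^{|v|}Z(v)$ contains an arc $C\subset M\setminus P$ of any sufficiently small prescribed diameter $\delta'$. By Lemma 2.5(2), there is a fixed $J$ such that $\operatorname{diam}T^{-j}C\le\varepsilon_*$ for $J\le j\le|v|-J$. For $0\le j<J$ the same bound holds if $\delta'$ is small.

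Thus $C$ is $(|v|-J)$-unstable, and $\delta'$ does not depend on $v$. Likewise, $Z(w)$ contains a $(|w|-J)$-stable arc of diameter $\delta'$ in $M\setminus P$. Apply Lemma 3.3 and then Lemma 3.2. The resulting conditions on $y$ are open, so $y$ can be taken regular. ∎

In particular, there is $k_0$ such that a right-long word and a left-long word, each of length at least $k_0$, can be joined across a gap of any prescribed length at least $k_0$.

**Lemma 3.6.** *We have $e^{nh}\le\#\mathcal L_n\le Ke^{nh}$. For every $\eta>0$ there is $n_0$ such that at most $\eta e^{nh}$ words of $\mathcal L_n$ lack a right-long prefix of length at least $n-n_0$. The same holds for left-long suffixes.*

*Proof.* The lower bound follows from submultiplicativity. Let $z_n$, $r_n$ and $l_n$ be the numbers of all, right-long and left-long words of length $n$, each divided by $e^{nh}$.

Suppose the longest right-long prefix of a word has length $j$. After one more letter, each further block of $m$ letters has at most $e^{hm/2}$ possibilities. Such words therefore contribute at most
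$$Ke^{-h(n-j)/2}\,r_j\tag{3.2}$$
to $z_n$. Put $Y_n=\max_{j\le n}z_j$. Then $Y_n\le K\max_{j\le n}r_j$, and similarly for $l_j$.

Gluing gives $z_{i+k_0+j}\ge e^{-hk_0}r_il_j$ for $i,j\ge k_0$. If $Y_n$ were unbounded, we would have $Y_{2n+k_0}\ge K^{-1}Y_n^2$ for all large $n$. Iterating would give exponential growth of $Y_n$ along a subsequence, although $n^{-1}\log z_n\to0$.

So $z_n$ is bounded. The remaining assertions follow by summing (3.2) over $j<n-n_0$. ∎

**Uniqueness.** We prove that $X\times X$ has only one measure of maximal entropy. Let $\nu$ be such a measure, and let $\mathcal A\subset\mathcal L_n^2$ have measure $\beta\ge\frac12$. Then
$$2nh\le\log2+\beta\log\#\mathcal A+(1-\beta)\log\#\mathcal L_n^2 .$$
By Lemma 3.6,
$$\#\mathcal A\ge K^{-1}e^{2nh}.\tag{3.3}$$

Suppose $\nu_1\ne\nu_2$ are ergodic measures of maximal entropy. Choose a cylinder to which they give different masses. Call a block *$\nu_i$-typical* if the frequency of this cylinder in it differs from its $\nu_i$-mass by less than one third of the difference of the masses.

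Fix $L$, let $n$ be large, and let $1\le i<L$. Let $\mathcal A_i\subset\mathcal L_{in}^2$ consist of the pairs whose $i$ consecutive $n$-blocks are all $\nu_1$-typical. Define $\mathcal B_i\subset\mathcal L_{(L-i)n}^2$ in the same way using $\nu_2$. By the ergodic theorem, (3.3) applies to both sets.

By Lemma 3.6, in at least half of the pairs in $\mathcal A_i$, both words become right-long after deleting at most $n_0$ final letters. The corresponding statement holds for $\mathcal B_i$ and initial letters. Here $n_0$ is independent of $L$ and $n$.

Make these deletions and glue in each coordinate, obtaining pairs of length $Ln+k_0$. The operation is boundedly many-to-one. It produces at least $K^{-1}e^{2Lnh}$ pairs, with $K$ independent of $L$ and $n$.

For large $n$, different values of $i$ give disjoint collections. Indeed, if $i<i'$, then block $i+1$ has frequency near the $\nu_2$-value in the first collection and near the $\nu_1$-value in the second. Hence
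$$(L-1)K^{-1}e^{2Lnh}\le\#\mathcal L_{Ln+k_0}^2\le Ke^{2Lnh},$$
which is false for large $L$.

Measures of maximal entropy exist on subshifts, and their ergodic components also have maximal entropy. So $X\times X$ has exactly one. It follows that $X$ has exactly one, say $\hat\mu$.

The relatively independent self-joining of $\hat\mu$ over its Pinsker factor has entropy $2h$, so it equals $\hat\mu\times\hat\mu$. Thus $\hat\mu$ has the Kolmogorov property; this is Ledrappier's argument [L]. By Lemma 2.5(3), $\mu=\pi_*\hat\mu$ is the unique measure of maximal entropy of $\overline T$ and of $T$.

**Gibbs bounds.** Let $B_n(x,\varepsilon)=\{y:d(\overline T^jy,\overline T^jx)\le\varepsilon\text{ for }0\le j\le n\}$. We claim that
$$\hat\mu[w]\le Ke^{-h|w|},\qquad \mu(B_n(x,2\varepsilon))\ge c_\varepsilon e^{-hn}\tag{3.4}$$
for all $w$, $x$ and $n$, where $c_\varepsilon>0$.

Choose a point $\omega^v$ in the cylinder of each $v\in\mathcal L_L$. The measures
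$$\hat\mu_L=\frac1{L\,\#\mathcal L_L}\sum_{v\in\mathcal L_L}\sum_{j<L}\delta_{\sigma^j\omega^v}$$
converge to $\hat\mu$, by uniqueness and the standard proof of the variational principle [Wa, Theorem 8.6]. At most $\#\mathcal L_j\,\#\mathcal L_{L-j-|w|}$ words contain $w$ at position $j$. Lemma 3.6 now gives the first bound.

That lemma also gives $n_0$ and $K$ such that every interval $[i-n_0,i]\subset[0,\infty)$ contains an index at which $r$ is at least $K^{-1}$, and one at which $l$ is.

Suppose $j$ and $L-j-n$ are large. Choose such indices just below $j-k$ and $L-j-n-k$, with $k$ from Lemma 3.5. That lemma produces at least $c'_\varepsilon e^{h(L-n)}$ words $v\in\mathcal L_L$ whose cells contain a point that $\varepsilon$-shadows $x$ from time $j$ to time $j+n$.

By Lemma 2.5(2), $\pi\sigma^j\omega^v\in B_n(x,2\varepsilon)$ for all these words. Average over $j$ and let $L\to\infty$. Since the Bowen ball is closed, the second bound follows. In particular, $\mu$ has full support.

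**Large deviations.** The function $\mathcal J$ is lower semicontinuous by Lemma 2.5(3).

First let $\mathcal K$ be closed and convex. Let $\mathcal A_n\subset\mathcal L_n$ consist of the words whose cylinders contain a point $\omega$ with $\mathcal E_n(\pi\omega)\in\mathcal K$. By (3.4),
$$\mu\{\mathcal E_n\in\mathcal K\}\le Ke^{-nh}\,\#\mathcal A_n .$$
If $\mathcal A_n$ is eventually empty, the upper bound is immediate. Otherwise, average the empirical measures of one such point from each cylinder. The argument of [Wa, Theorem 8.6] and Lemma 2.5(3) give an invariant $\nu\in\mathcal K$ with $h(\nu)\ge\limsup_n n^{-1}\log\#\mathcal A_n$.

This is the upper bound for convex sets. A general closed set is compact. Cover it by finitely many small closed convex neighbourhoods and use the lower semicontinuity of $\mathcal J$.

For the lower bound, let $\nu\in\mathcal U$ be invariant and let $\eta>0$. Specification implies that $\mathcal U$ contains an ergodic $\nu'$ with $h(\nu')>h(\nu)-\eta$ [PS, Theorem 2.1].

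Apply the ergodic theorem and Katok's entropy formula [Ka, Theorem 1.1]. For small $\varepsilon$ and all large $n$, they give at least $e^{n(h(\nu)-2\eta)}$ disjoint balls $B_n(x,2\varepsilon)$ on which $\mathcal E_n\in\mathcal U$. Summing (3.4) over these balls yields
$$\liminf_{n\to\infty}\frac1n\log\mu\{\mathcal E_n\in\mathcal U\}\ge h(\nu)-h-2\eta .$$
Letting $\eta\to0$ completes the proof. ∎

**Remark 3.7.** Uniqueness of $\mu$ and density of periodic measures in the ergodic measures hold on the original phase space $M$. The collapse is needed for specification: an orbit that follows a vertical orbit through the middle of the table for $n$ steps needs time at least proportional to $n$ to reach a semicircle. The large deviation principle covers all continuous observables that are constant on each segment of $P$ and have a limit at each end of $M$. We do not claim it for other observables, for the Liouville measure, or for the billiard flow.
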